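# A matrix Parisi formula for projections of Gaussian data, and the exact conditioning of probit regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take $n$ Gaussian points in dimension proportional to $n$. For every fixed $k$, we determine the limit of the set of empirical laws of all their $k$-dimensional projections. The limit is convex, and its support function is a Parisi formula with a matrix order parameter. This proves the conjectures of Montanari and Zhou on projection pursuit and on non-convex multi-index empirical risk minimization. For probit regression, we deduce the sharp threshold for strong log-concavity and the exact limit of the condition number.

## 1. Introduction and results

### 1.1 Previous work

Chak, Rico and Zanella [CRZ] showed that the probit likelihood with Gaussian design has bounded condition number when $d/n$ is small enough. They left open the true threshold and the value of the condition number. An extreme Hessian eigenvalue is a non-convex optimum over two directions, the parameter and the eigenvector. Their question is thus the case $k=2$ of a general one: *which empirical laws arise as $k$-dimensional projections of Gaussian data?*

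The best previous results are as follows.

- Diaconis and Freedman [DF] treated $n/d\to\infty$. In the proportional regime, [BKN, MZ1] gave inner and outer bounds. The laws reachable by classes of efficient algorithms are studied in [MZ2, HSS].
- Montanari and Zhou conjectured a formula for the optimum of any bounded continuous empirical risk over $k$ directions, without labels [MZ2, §2] and with labels [MZ3, §2].
- For $k=1$, the free energy was recently determined by OpenAI [O] and Aronow–Lopatto [AL], and with random activations by Fu–Sohn [FS]. See also [CM, CCGM].
- For $k\ge2$, exact asymptotics were known for convex risks and for topologically trivial landscapes [AMS, MS].

To my knowledge, the following are new: Theorem 1 and Corollary 3 for all $k\ge2$, Theorem 2 for all $k\ge 1$, and Theorem 4.

### 1.2 The formula

Fix $k\ge1$ and let $n\to\infty$ with $n/N\to\alpha\in(0,\infty)$. Let $g_1,\dots,g_n$ be the rows of an $n\times N$ standard Gaussian matrix $G$. Let $w_1,w_2,\dots$ be i.i.d. *marks* with law $\nu$ on $\mathbb R^p$, independent of $G$. Put
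$$\mathcal O_N=\{\sigma\in\mathbb R^{N\times k}:\sigma^\top\sigma=I\},\qquad \hat\mu_\sigma=\frac1n\sum_{i\le n}\delta_{(\sigma^\top g_i,\,w_i)} .$$
We write $d\sigma$ for the uniform probability on $\mathcal O_N$, $P(h)=\int h\,dP$, and $C_b=C_b(\mathbb R^k\times\mathbb R^p)$.

A *scheme* $\mathsf s$ consists of numbers $0=\zeta_0<\zeta_1<\dots<\zeta_K$ and $k\times k$ matrices $\Delta_0,\dots,\Delta_K\succeq0$ with sum $I$. With independent $z_l\sim N(0,\Delta_l)$ and $w\sim\nu$, define
$$f_K=h,\qquad f_{l-1}(x,w)=\frac1{\zeta_l}\log\mathbb E_{z_l}e^{\zeta_lf_l(x+z_l,w)},\qquad V(h;\mathsf s)=\mathbb Ef_0(z_0,w).\tag{1}$$
For $U\succ0$ let $U_l=U+\sum_{j\ge l}\zeta_j\Delta_j$ and
$$h_U(x,w)=\sup_a\big\{h(x+a,w)-\tfrac12a^\top U^{-1}a\big\},\qquad J(U;\mathsf s)=\tfrac12\operatorname{tr}(\Delta_0U_1^{-1})+\sum_{l=1}^K\frac1{2\zeta_l}\log\frac{\det U_l}{\det U_{l+1}} .$$
The zero-temperature formula is
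$$\mathcal V(h)=\inf_{\mathsf s,\,U}\big\{V(h_U;\mathsf s)+\alpha^{-1}J(U;\mathsf s)\big\}.\tag{2}$$

We identify a scheme with $\zeta_K=1$ with the nondecreasing step path $q$ that equals $q_l=\Delta_0+\dots+\Delta_l$ on $[\zeta_l,\zeta_{l+1})$. Let $\mathcal Q$ be the set of these paths, and $\mathcal Q^\circ$ the subset with $\Delta_K\succ0$. With $D_l=\sum_{j\ge l}\zeta_j\Delta_j$ and $c_l=\zeta_{l-1}^{-1}-\zeta_l^{-1}$, set
$$2S(q)=\operatorname{tr}(\Delta_0D_1^{-1})+\frac1{\zeta_1}\log\det D_1-\sum_{l=2}^Kc_l\log\det D_l,\qquad \mathcal P(h)=\inf_{q\in\mathcal Q^\circ}\big\{V(h;q)+\alpha^{-1}S(q)\big\}.\tag{3}$$
Refining the partition of a path changes neither $V$ nor $S$.

**Theorem 1.** For every $k$, $\alpha$ and $h\in C_b$, almost surely
$$\frac1n\log\int e^{n\hat\mu_\sigma(h)}d\sigma\to\mathcal P(h),\qquad \max_{\sigma\in\mathcal O_N}\hat\mu_\sigma(h)\to\mathcal V(h).$$

Formula (2) is the one conjectured in [MZ2], where it is written through a PDE with a nondecreasing coefficient $\mu(t)$. For a step function $\mu$, the Cole–Hopf transform turns that PDE into (1), and the entropy term there equals $J/\alpha$. Approximating a general $\mu$ from below by step functions does not increase the PDE term, and the entropy term converges. So the two infima agree.

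Linear optimization identifies only the convex hull of the attainable laws. The next theorem identifies the set itself. Let
$$\mathcal F_{k,\alpha}=\{P:\ P(h)\le\mathcal V(h)\text{ for all }h\in C_b\}.$$

**Theorem 2.** Almost surely, $\{\hat\mu_\sigma:\sigma\in\mathcal O_N\}$ converges to the compact convex set $\mathcal F_{k,\alpha}$ in Hausdorff distance for the bounded-Lipschitz metric. Moreover, almost surely, the law of $\hat\mu_\sigma$ under $d\sigma$ satisfies a large deviation principle with speed $n$ and rate $\sup_h\{P(h)-\mathcal P(h)\}$.

**Corollary 3.** Let $x_i\sim N(0,I_d)$ and $y_i=\varphi(W_*^\top x_i,\varepsilon_i)$. Here $W_*$ has $k_*$ orthonormal columns, the $\varepsilon_i$ are independent i.i.d. noise, and $n/d\to\alpha$. For bounded continuous $h$, almost surely
$$\max_{W\in\mathcal O_d}\frac1n\sum_ih(y_i,W^\top x_i)\to\max_{R\in\mathbb R^{k_*\times k},\ \|R\|\le1}\mathcal V(h^R).$$
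The mark is $w=(y,\xi)$ with $\xi=W_*^\top x$, and $h^R(z,w)=h\big(y,R^\top\xi+(I-R^\top R)^{1/2}z\big)$.

Conjugating $\Delta_l$ and $U$ by $(I-R^\top R)^{1/2}$ leaves $J$ unchanged when $\|R\|<1$. This gives the formula conjectured in [MZ3].

### 1.3 Probit regression

As in [CRZ], let $x_i\sim N(0,I_d)$ and $y_i=\pm1$ with $\mathbb P(y_i=1\mid x_i)=\Phi(\beta_0+\gamma_0x_{i1})$. Let $d/n\to r\in(0,1)$ and $X_i=y_i(1,x_i)$. The negative log-likelihood has Hessian
$$\sum_i\psi(X_i\cdot\theta)X_iX_i^\top,\qquad \psi=-(\log\Phi)'',$$
where $\psi$ decreases from $1$ to $0$. Let $m$ be the infimum over $\theta$ of its smallest eigenvalue, and $L$ the supremum of its largest.

Write $X_i=(w_i,g_i)$ with $w_i=(y_i,y_ix_{i1})$. Then $g_i$ is standard Gaussian and independent of $w_i$. Let $\mathcal M_r$ be the set of laws of
$$(A,B)=\big(a\cdot(z,w),\,b\cdot(z,w)\big),\qquad \operatorname{Law}(z,w)\in\mathcal F_{2,1/r},\quad a,b\text{ unit vectors in }\mathbb R^4 .$$
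Put $\Theta(t,P)=\mathbb E_P[\psi(tA)B^2]$ and
$$e(r)=\min_{P\in\mathcal M_r}P(A<0),\qquad m_\infty=\inf_{t\ge0,\,P\in\mathcal M_r}\Theta(t,P),\qquad L_\infty=\sup_{t\ge0,\,P\in\mathcal M_r}\Theta(t,P).$$

**Theorem 4.** The equation $e(r)=r$ has a unique solution $r_*\in(0,1)$. Almost surely:

1. If $r<r_*$, then $m/n\to m_\infty>0$ and $L/n\to L_\infty<\infty$. Hence $L/m\to L_\infty/m_\infty$.
2. If $r>r_*$, then $m=0$ for all large $n$.
3. For $r$ slightly above $r_*$, the maximum likelihood estimator (MLE) still exists for all large $n$.

When $\beta_0=\gamma_0=0$, we have $r_*>0.13$.

Thus strong log-concavity is lost strictly before the Candès–Sur transition [CS] for existence of the MLE. In the null case, the sufficient condition of [CRZ] stops at $r\approx0.024$. We make no claim about the condition number at $r=r_*$.

### 1.4 Method

The upper bound uses Mourrat's contact-point method [M1, M2]. The lower bound uses the scheme of Aizenman, Sims and Starr [ASS] together with one observation: deleting a dimension amounts to adding a data point with the constraint $\sigma^\top g=0$. So $-S$ is itself a value of $V$, and no conjugate order parameter is needed. Theorem 2 follows from differentiability of $\mathcal P$, proved as in [P4].

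## 2. Preliminaries

Call $h\in C_b$ *smooth* if its $x$-derivatives of every order are bounded, and let $L_h=\sup|\nabla_xh|$. In Sections 2–4, $h$ is smooth unless stated otherwise.

Let $z\sim N(0,\Delta)$. If $B$ and $B-\zeta\Delta$ are both positive definite or both negative definite, then
$$\frac1\zeta\log\mathbb E\,e^{\frac\zeta2(x+z)^\top B^{-1}(x+z)}=\frac12x^\top(B-\zeta\Delta)^{-1}x+\frac1{2\zeta}\log\frac{\det B}{\det(B-\zeta\Delta)}.\tag{4}$$

**Lemma 2.1.** Let $q,q'\in\mathcal Q$.

(a) If $\int_s^1(q'-q)\succeq-\delta I$ for all $s\in[0,1]$, then $V(h;q')\le V(h;q)+L_h^2\delta/2$.

(b) For all $h,\phi\in C_b$, $\ \frac{d^2}{dt^2}V(h+t\phi;q)\le\|\phi\|_\infty^2$.

For $k=1$, the computation behind (a) appears in [CM, CCGM].

*Proof.* Given $w$, consider the chain $Y_0=z_0$, $Y_l=Y_{l-1}+z_l$, with the law of $z_l$ tilted by $\exp\zeta_l(f_l(Y_l)-f_{l-1}(Y_{l-1}))$.

(a) Differentiating (1) shows that $M_l=\nabla f_l(Y_l)$ is a martingale bounded by $L_h$. So $\Pi_l=\mathbb EM_lM_l^\top$ is nondecreasing, with trace at most $L_h^2$. By the heat equation,
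$$\partial_{\Delta_l}V=\tfrac12\big(\mathbb E\nabla^2f_l(Y_l)+\zeta_l\Pi_l\big),\qquad \partial_{\Delta_{l+1}}V=\tfrac12\big(\mathbb E\nabla^2f_l(Y_l)+\zeta_{l+1}\Pi_l\big).$$
Hence $\partial_{q_l}V=-\frac12(\zeta_{l+1}-\zeta_l)\Pi_l$. Put $q$ and $q'$ on a common partition and set $\Pi_{-1}=0$. Summing by parts, the derivative of $V$ along the segment from $q$ to $q'$ is
$$-\frac12\sum_{l<K}\operatorname{tr}\Big[(\Pi_l-\Pi_{l-1})\int_{\zeta_l}^1(q'-q)\Big]\le\frac{L_h^2\delta}2 .$$

(b) The sequence $\partial_tf_l(Y_l)$ is a martingale ending at $\phi(Y_K,w)$. The second derivative is the sum of its expected squared increments, weighted by $\zeta_l\le1$. ∎

### Cascades

For $q\in\mathcal Q$, let $(\omega_\gamma)_{\gamma\in\mathbb N^{K-1}}$ be the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_{K-1}$. Let $\gamma\wedge\gamma'$ be the length of the common prefix.

Attach independent variables to the vertices of the tree, identically distributed within each level. Let $\Xi_\gamma$ be a fixed function of those on the path to $\gamma$, with $\Xi_\gamma$ and $e^{\Xi_\gamma}$ integrable. We use two standard facts ([P1, §2.3 and Ch. 4], [DM, Ch. 5]).

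- **(C1)** Given the root variable, the mean of $\log\sum_\gamma\omega_\gamma e^{\Xi_\gamma}$ is obtained by applying $\zeta_l^{-1}\log\mathbb Ee^{\zeta_l(\cdot)}$ at the levels $l=K-1,\dots,1$. Its conditional variance is bounded in terms of $(\zeta_l)$ alone.
- **(C2)** Sample $\gamma,\gamma'$ independently with weights proportional to $\omega_\gamma e^{\Xi_\gamma}$. Averaged over all randomness, the event $\gamma\wedge\gamma'\ge l$ has probability $1-\zeta_l$.

In particular,
$$V(h;q)=\mathbb E\log\langle e^{h(z,w)}\rangle_q.\tag{5}$$
Here $\langle\cdot\rangle_q$ samples $\gamma$ from $\omega$. The vector $z$ is the sum of $N(0,\Delta_l)$ vectors attached to the path to $\gamma$, plus a fresh $N(0,\Delta_K)$ vector. Two samples have cross-covariance $q_{\gamma\wedge\gamma'}$.

### Synchronization

Enumerate as $\xi_1,\xi_2,\dots$ the finite products $R\mapsto\prod_a\lambda_a^\top R^{\circ j}\lambda_a$, where $\lambda_a\in\mathbb Q^k$ and $R^{\circ j}$ is an entrywise power. Scale each to be bounded by $1$ and $1$-Lipschitz on $\{\|R\|\le1\}$. Each $\xi_j(\sigma^\top\sigma')$ is a positive semidefinite kernel. Let $H_j$ be independent centered Gaussian processes on $\mathcal O_N$ with these covariances.

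For i.i.d. samples $\sigma^1,\sigma^2,\dots$ from a random measure on $\mathcal O_N$, let $R_{ab}=(\sigma^a)^\top\sigma^b$.

**Theorem (Panchenko [P2, §§5–6], [P3, §5]).** Suppose that a distributional limit of such arrays satisfies
$$\ell\,\mathbb E[f\,\xi_j(R_{1,\ell+1})]=\mathbb Ef\;\mathbb E\xi_j(R_{12})+\sum_{a=2}^\ell\mathbb E[f\,\xi_j(R_{1a})]\tag{6}$$
for all $j,\ell$ and all bounded continuous functions $f$ of $(R_{ab})_{a,b\le\ell}$. Then $R_{ab}=\Upsilon(\operatorname{tr}R_{ab})$ for a continuous nondecreasing map $\Upsilon$ into the positive semidefinite matrices.

The array of traces satisfies the scalar Ghirlanda–Guerra identities, so it is a limit of cascade arrays [P1, Ch. 2]. Consequently there are $q^{(i)}\in\mathcal Q$ such that
$$\big(q^{(i)}_{\gamma^a\wedge\gamma^b}\big)_{a\ne b}\to(R_{ab})_{a\ne b}\quad\text{in law}.\tag{7}$$

### The enriched model

Fix a partition $(\zeta_l)$ of $[0,1]$ and matrices $b=(b_0,\dots,b_{K-1})$ with $b_l\succeq0$. Put $|b|=\sum_l\operatorname{tr}b_l$. Attach to each vertex of level $l$ an $N\times k$ matrix with independent $N(0,b_l)$ rows. Let $y_\gamma$ be their sum along the path to $\gamma$.

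For $x\in\mathcal X=\prod_j[0,2^{1-j}]$ and $\pi(t)$ Poisson with mean $t$, define
$$Z_N=\sum_\gamma\omega_\gamma\int\exp\Big\{\sum_{i\le\pi(t)}h(\sigma^\top g_i,w_i)+\sqrt N\operatorname{tr}(\sigma^\top y_\gamma)+N^{3/8}\sum_jx_jH_j(\sigma)\Big\}d\sigma .$$
Let $\langle\cdot\rangle$ be the Gibbs average, and set
$$F_N(t,b,x)=\mathbb E\log Z_N,\qquad \tilde F_N=F_N-4N^{3/4}\sum_j(x_j-2^{-j})^2 .$$
Gaussian integration by parts gives
$$0\le\partial_{x_j}F_N\le2N^{3/4}x_j.\tag{8}$$
Hence $\tilde F_N(t,b,x)=F_N(t,b,0)+O(N^{3/4})$ uniformly.

**Lemma 2.2.** Along a sequence of $N$, suppose that $t=O(N)$, $|b|=O(1)$, and $x$ maximizes $\tilde F_N(t,b,\cdot)$ up to $O(\sqrt N)$. Then there are a subsequence and paths $q^{(i)}\in\mathcal Q$ with the following properties.

(a) The law of $R_{12}$ under $\mathbb E\langle\cdot\rangle$ converges to the limit of the laws of $q^{(i)}(s)$, with $s$ uniform on $[0,1)$.

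(b) For $\phi\in C_b$, $j\ge0$ and fresh data $(g_a',w_a')$,
$$\mathbb E\log\Big\langle\exp\sum_{a\le j}\phi(\sigma^\top g_a',w_a')\Big\rangle\to j\lim_iV(\phi;q^{(i)}).$$

*Proof.* First, $\operatorname{Var}\log Z_N=O(N)$. Indeed, given the data, the $H_j$ and the root matrix, the variance is $O(1)$ by (C1). The conditional mean changes by $O(1)$ when one data point is added or changed. It is also $O(\sqrt N)$-Lipschitz in the Gaussian variables defining the $H_j$ and the root matrix.

Fix $j$. By (8) and near-maximality,
$$2^{-j}-o(1)\le x_j\le\tfrac43\,2^{-j}+o(1).$$
Let $\varphi(s)=\log\langle e^{sH_j}\rangle$ and $s=N^{1/4}$. Then $\varphi(\pm s)$ is the change in $\log Z_N$ when $x_j$ moves by $\pm N^{-1/8}$. Near-maximality and the variance bound give
$$\mathbb E[\varphi(s)+\varphi(-s)]=O(\sqrt N),\qquad\mathbb E|\varphi(s)-\mathbb E\varphi(s)|=O(\sqrt N).$$
By Jensen's inequality,
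$$\varphi(s)+\varphi(-s)\ge s\langle|H_j(\sigma^1)-H_j(\sigma^2)|\rangle-\log2,\qquad 0\le\varphi(s)-s\langle H_j\rangle\le\varphi(s)+\varphi(-s).$$
It follows that $\mathbb E\langle|H_j-\mathbb E\langle H_j\rangle|\rangle=O(N^{1/4})$.

By integration by parts, the two sides of (6) at size $N$ differ by
$$\frac{\big|\mathbb E\langle fH_j(\sigma^1)\rangle-\mathbb E\langle f\rangle\,\mathbb E\langle H_j\rangle\big|}{N^{3/8}x_j}=O(N^{-1/8}).$$
So every subsequential limit satisfies (6), and (7) gives (a).

For (b), the Gibbs average lies in a fixed compact subinterval of $(0,\infty)$, where $\log$ is a uniform limit of polynomials. Integrating out the fresh data, its $\ell$-th moment is the mean of a bounded continuous function of $(R_{ab})_{a,b\le\ell}$, with $R_{aa}=I$. The same function gives the moments of the cascade average (5) with $j$ independent fields. By (C1), the expected logarithm of that average is $jV(\phi;q^{(i)})$. Now apply (7). ∎

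## 3. The upper bound

Fix $q\in\mathcal Q^\circ$ and use its partition in the enriched model. Put $T_l=I-\int_{\zeta_l}^1q$.

The next lemma treats the model without data. It replaces, by a direct computation, the convexity of the spherical initial condition used in [C].

**Lemma 3.1.** For large $N$ and all $b$,
$$F_N(0,b,0)\le NS(q)+\frac N2\sum_{l<K}\operatorname{tr}(b_lT_l)+C\sqrt N(1+|b|).$$

*Proof.* Let $B_1=D_1^{-1}$ and $B_{l+1}=B_l+\zeta_lb_l$.

Write a standard Gaussian $N\times k$ matrix in polar form $\sigma\rho$, with $\sigma$ uniform and independent of $\rho$. By the central limit theorem, the event
$$\mathcal E=\{NI\preceq\rho^2\preceq(N+\sqrt N)I\}$$
has probability bounded below.

The function $O\mapsto\int e^{\operatorname{tr}(y^\top\sigma O\rho)}d\sigma$ is convex, and it is constant on orthogonal matrices. On $\mathcal E$, the matrix $\sqrt N\rho^{-1}$ is a contraction, so it lies in their convex hull. Therefore
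$$\mathbb P(\mathcal E)\int e^{\sqrt N\operatorname{tr}(y^\top\sigma)}d\sigma\le\mathbb E\big[1_{\mathcal E}\,e^{\operatorname{tr}(y^\top\sigma\rho)}\big].$$
On $\mathcal E$ we also have $\operatorname{tr}((B_K-I)\rho^2)\le N\operatorname{tr}(B_K-I)+\sqrt N\operatorname{tr}B_K$. Insert the factor $e^{-\operatorname{tr}((B_K-I)\rho^2)/2}$, drop the indicator and compute the Gaussian integral:
$$\log\int e^{\sqrt N\operatorname{tr}(y^\top\sigma)}d\sigma\le\frac N2\big(\operatorname{tr}B_K-k-\log\det B_K\big)+\frac12\operatorname{tr}(yB_K^{-1}y^\top)+C\sqrt N(1+|b|).$$

The recursion in (C1) is monotone. Using (4) at each level, and leaving aside the error term, $2F_N(0,b,0)/N$ is at most
$$\operatorname{tr}B_K-k+\sum_{l=2}^Kc_l\log\det B_l+\frac1{\zeta_1}\log\det D_1+\operatorname{tr}(b_0D_1).$$
Now use $\log\det B_l\le\operatorname{tr}(B_lD_l)-k-\log\det D_l$. The bound becomes
$$2S(q)-\operatorname{tr}(\Delta_0D_1^{-1})-\frac k{\zeta_1}+\operatorname{tr}(b_0D_1)+\Big[\operatorname{tr}B_K+\sum_{l=2}^Kc_l\operatorname{tr}(B_lD_l)\Big].\tag{9}$$

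Summation by parts gives $D_{l+1}=T_l-\zeta_lq_l=T_{l+1}-\zeta_{l+1}q_l$. Hence
$$T_0=D_1,\qquad T_1=D_1+\zeta_1\Delta_0,\qquad I+\sum_{j>l}c_jD_j=T_l/\zeta_l\quad(l\ge1).$$
The bracket in (9) therefore equals
$$\frac{\operatorname{tr}(B_1T_1)}{\zeta_1}+\sum_{l=1}^{K-1}\operatorname{tr}(b_lT_l)=\frac k{\zeta_1}+\operatorname{tr}(\Delta_0D_1^{-1})+\sum_{l=1}^{K-1}\operatorname{tr}(b_lT_l).$$
So (9) equals $2S(q)+\sum_{l<K}\operatorname{tr}(b_lT_l)$. ∎

**Proposition 3.2.** $\limsup_N N^{-1}F_N(\alpha N,0,0)\le\alpha V(h;q)+S(q)$.

*Proof.* Fix $\delta>0$ and let $a=V(h;q)+(L_h^2+1)\delta$. Maximize
$$\Psi(t,b,x)=\tilde F_N(t,b,x)-ta-\frac N2\sum_{l<K}\operatorname{tr}\big(b_l(T_l+\delta I)\big)$$
over $t\in[0,\alpha N]$, $b_l\succeq0$ and $x\in\mathcal X$. By Lemma 3.1, $\Psi\le CN-N\delta|b|/4$ for large $N$. So a maximizer exists and has $|b|=O(1)$.

Suppose that the maximizer has $t>0$ for infinitely many $N$, and apply Lemma 2.2 there. The condition $\partial_t\Psi\ge0$ reads $\mathbb E\log\langle e^{h(\sigma^\top g',w')}\rangle\ge a$. Thus
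$$\lim_iV(h;q^{(i)})\ge a.\tag{10}$$

For a unit vector $\lambda$, the derivative of $\Psi$ as $b_l$ increases in the direction $\lambda\lambda^\top$ is at most $0$. By integration by parts, this says
$$\mathbb E\big\langle\lambda^\top R_{12}\lambda\;1\{\gamma^1\wedge\gamma^2\ge l\}\big\rangle\ge\int_{\zeta_l}^1\lambda^\top q\lambda-\delta .$$
Let $Q$ be the quantile function of $\lambda^\top R_{12}\lambda$. By (C2) the event has probability $1-\zeta_l$, so the left side is at most $\int_{\zeta_l}^1Q$.

The function $s\mapsto\int_s^1Q$ is concave, while $s\mapsto\int_s^1\lambda^\top q\lambda$ is affine between consecutive $\zeta_l$. Therefore
$$\int_s^1Q\ge\int_s^1\lambda^\top q\lambda-\delta\qquad\text{for all }s\in[0,1].$$

Each $\lambda^\top q^{(i)}\lambda$ is nondecreasing, so it is its own quantile function. By Lemma 2.2(a) and equicontinuity in $(s,\lambda)$, for large $i$ we have $\int_s^1(q^{(i)}-q)\succeq-2\delta I$ for all $s$. Lemma 2.1(a) then gives $V(h;q^{(i)})\le a-\delta$, contradicting (10).

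So the maximizer has $t=0$ for large $N$. Lemma 3.1 gives $\Psi(\alpha N,0,0)\le\max\Psi\le NS(q)+o(N)$. Let $\delta\to0$. ∎

## 4. The lower bound

Set $b=0$ and drop it from the notation. For $\epsilon\in(0,1)$ let
$$\chi_\epsilon(z)=-\frac{|z|^2}{2\epsilon}-\frac k2\log\epsilon,\qquad S_\epsilon(q)=-V(\chi_\epsilon;q).$$
By (4) and (3),
$$S_\epsilon(q)=J(\epsilon I;q)+\tfrac k2\log\epsilon=S\big(q/(1+\epsilon)\big)+\tfrac k2\log(1+\epsilon).\tag{11}$$
Fix $M>0$ and put $\chi=\max(\chi_\epsilon,-M)$. Below, $C_0$ depends only on $k$ and $\alpha$.

**Lemma 4.1.** Uniformly in $t\le\alpha N$ and $x\in\mathcal X$,
$$F_N(t,x)-F_{N-1}(t,x)\ge-\mathbb E\log\langle e^{\chi(\sigma^\top g')}\rangle-C_0(1+L_h^2)\epsilon-o(1),$$
where the Gibbs average is in dimension $N$.

*Proof.* Let $a^\top$ be the last row of $\sigma$, and $z=\sqrt Na$. Under $d\sigma$, the law $\rho_N$ of $z$ tends to $N(0,I)$. Given $a$, the other rows form the matrix $\tau(I-aa^\top)^{1/2}$, with $\tau$ uniform on $\mathcal O_{N-1}$.

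Let $Z_N(z)$ be the partition function of this slice. On the slice,
$$\|\sigma^\top\sigma'-\tau^\top\tau'\|\le3|a|^2,$$
and the difference vanishes when $\tau=\tau'$.

Interpolate between the Gaussian fields on the slice and those of the model in dimension $N-1$. Each data point contributes at most $\frac32L_h^2|a|^2$ to the derivative. The fields $H_j$ contribute $O(N^{3/4}|a|^2+N^{-1/4})$. Hence
$$\mathbb E\log Z_N(z)\ge F_{N-1}(t,x)-\tfrac32\alpha L_h^2|z|^2-CN^{-1/4}(1+|z|^2).$$

We have $Z_N\langle e^{\chi(z)}\rangle\ge\int Z_N(z)e^{\chi_\epsilon(z)}\rho_N(dz)$. The mass of $e^{\chi_\epsilon}\rho_N$ tends to $(1+\epsilon)^{-k/2}$. After normalization, its second moment tends to $k\epsilon/(1+\epsilon)$. Jensen's inequality for the normalized measure gives
$$F_N(t,x)+\mathbb E\log\langle e^{\chi(z)}\rangle\ge F_{N-1}(t,x)-C_0(1+L_h^2)\epsilon-o(1).$$

Finally, the Gibbs measure is rotation invariant in law. So $\sigma^\top g'$ may be replaced by $(|g'|/\sqrt N)\,z$. Since $\chi$ is Lipschitz and constant outside a ball, removing the factor $|g'|/\sqrt N$ costs $o(1)$. ∎

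**Proposition 4.2.** For every $\epsilon\in(0,1)$,
$$\liminf_NN^{-1}F_N(\alpha N,0)\ge\inf_{q\in\mathcal Q}\{\alpha V(h;q)+S_\epsilon(q)\}-C_0(1+L_h^2)\epsilon .$$

*Proof.* Let $a_N=\max_x\tilde F_N(\alpha N,x)$, which equals $F_N(\alpha N,0)+o(N)$. Take a subsequence realizing $\liminf(a_N-a_{N-1})$. This limit is at most $\liminf a_N/N<\infty$.

Let $t=\alpha(N-1)$, and let $x$ attain $a_{N-1}$. The penalties at sizes $N$ and $N-1$ differ by $o(1)$. With the Gibbs average at $(N,t,x)$, Lemma 4.1 gives
$$\begin{aligned}a_N-a_{N-1}&\ge\tilde F_N(\alpha N,x)-\tilde F_{N-1}(t,x)\\&\ge\mathbb E\log\Big\langle\exp\sum_{a\le\pi(\alpha)}h(\sigma^\top g_a',w_a')\Big\rangle-\mathbb E\log\langle e^{\chi(\sigma^\top g')}\rangle-C_0(1+L_h^2)\epsilon-o(1).\end{aligned}$$
The left side is bounded above along the subsequence, and the last line is bounded below. So $x$ maximizes $\tilde F_N(\alpha N,\cdot)$, and hence $\tilde F_N(t,\cdot)$, up to $O(1)$.

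Lemma 2.2 therefore applies. Along a further subsequence, the difference of the two expectations tends to
$$\lim_i\big\{\alpha V(h;q^{(i)})-V(\chi;q^{(i)})\big\}.$$

It remains to remove the truncation. By (5) and two applications of Jensen's inequality, for every $q\in\mathcal Q$,
$$V(\chi;q)-V(\chi_\epsilon;q)\le\mathbb E\log\big(1+e^{-M-\langle\chi_\epsilon\rangle_q}\big)\le\mathbb E\log\big(1+e^{-M-\chi_\epsilon(z)}\big),\qquad z\sim N(0,I).$$
The right side does not depend on $q$, and it tends to $0$ as $M\to\infty$. ∎

## 5. Proof of Theorem 1

**Free energy for smooth $h$.** Lemma 2.1(a) gives $V(h;q/(1+\epsilon))\le V(h;q)+L_h^2\epsilon/2$. Combine this with (11) and Propositions 3.2 and 4.2, and let $\epsilon\to0$. We obtain
$$N^{-1}F_N(\alpha N,0)\to\alpha\mathcal P(h).$$
Replacing $\pi(\alpha N)$ by $n$ costs $o(N)$. The bounded-differences inequality and Borel–Cantelli give almost sure convergence.

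**Maximum for smooth $h$.** Almost surely $\|G\|\le C\sqrt n$ for large $n$. So $\sigma\mapsto\hat\mu_\sigma(h)$ is $CL_h$-Lipschitz. A ball of radius $\delta$ in $\mathcal O_N$ has measure at least $(\delta/C)^{Nk}$. Comparing the integral with the maximum gives
$$\max_\sigma\hat\mu_\sigma(h)\to E(h):=\lim_{\beta\to\infty}\mathcal P(\beta h)/\beta .$$

To prove $E(h)\le\mathcal V(h)$, fix $(\mathsf s,U)$ and put $O_\beta=(I-U/\beta)^{1/2}$ for large $\beta$. Define $q^\beta\in\mathcal Q^\circ$ by the levels $(\zeta_l/\beta,\,O_\beta\Delta_lO_\beta)$ for $l\le K$, followed by the level $(1,U/\beta)$. Formula (3) gives $S(q^\beta)/\beta\to J(U;\mathsf s)$.

For $z\sim N(0,U/\beta)$, Laplace's method gives
$$\beta^{-1}\log\mathbb E_ze^{\beta h(x+z,w)}\to h_U(x,w),$$
boundedly and locally uniformly in $x$. So $V(\beta h;q^\beta)/\beta\to V(h_U;\mathsf s)$, and $E(h)\le\mathcal V(h)$.

For the converse, apply Proposition 4.2 to $\beta h$ with $\epsilon=\beta^{-2}$. Given $q\in\mathcal Q$, let $\mathsf s$ have levels $(\beta\zeta_l,\Delta_l)$, and let $U=I/\beta$. Then
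$$\frac{V(\beta h;q)}\beta=V(h;\mathsf s)\ge V(h_U;\mathsf s)-\frac{L_h^2}{2\beta},\qquad\frac{S_\epsilon(q)}\beta=J(U;\mathsf s)-\frac{k\log\beta}\beta .$$
Hence $\mathcal P(\beta h)/\beta\ge\mathcal V(h)-O(\beta^{-1}\log\beta)$, and $E(h)=\mathcal V(h)$.

**General $h$.** Choose a continuous $\nu$-integrable function $\kappa\ge0$ that tends to infinity at infinity. Almost surely, for large $n$, every $\hat\mu_\sigma$ lies in the deterministic compact set
$$\mathcal K=\{P:\ P(|z|^2+\kappa(w))\le C\}.$$
For $h\in C_b$ and $\delta>0$, tightness provides smooth $h^-\le h\le h^+$ with $\sup_{P\in\mathcal K}P(h^+-h^-)\le\delta$. All quantities in the theorem are monotone in $h$. So both limits extend to $C_b$, as does the identity $\mathcal V(h)=\lim_\beta\mathcal P(\beta h)/\beta$. ∎

## 6. Proofs of Theorem 2 and Corollary 3

The set $\mathcal F=\mathcal F_{k,\alpha}$ is closed and convex. Testing against truncations of $|z|^2+\kappa(w)$ shows that $\mathcal F\subset\mathcal K$.

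**Every projection is close to $\mathcal F$.** The compact set $\{P\in\mathcal K:\operatorname{dist}(P,\mathcal F)\ge\delta\}$ is covered by finitely many sets $\{P(h)>\mathcal V(h)+\eta\}$ with $\eta>0$. By Theorem 1, eventually none of these contains any $\hat\mu_\sigma$.

**Every $P\in\mathcal F$ is approached.** Fix $\phi=(\phi_1,\dots,\phi_j)$ with entries in $C_b$, and let $\Lambda(\lambda)=\mathcal P(\lambda\cdot\phi)$.

By Theorem 1, $\Lambda$ is a limit of convex functions, so it is convex. By (3) and Lemma 2.1(b), $\Lambda(\lambda)-\frac12|\lambda|^2\sup|\phi|^2$ is an infimum of concave functions, so it is concave. Therefore $\Lambda$ is differentiable.

Fix $\delta>0$. We have $\Lambda(\beta\lambda)/\beta\to\mathcal V(\lambda\cdot\phi)\ge\lambda\cdot P(\phi)$. So the convex function
$$\Lambda(\lambda)-\lambda\cdot P(\phi)+\delta|\lambda|$$
tends to infinity along every ray. It has a minimizer $\lambda_0$, and $|\nabla\Lambda(\lambda_0)-P(\phi)|\le\delta$.

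By Theorem 1, differentiability and Chernoff's bound, the Gibbs measure with potential $\lambda_0\cdot\phi$ gives exponentially small mass to
$$\{\sigma:|\hat\mu_\sigma(\phi)-\nabla\Lambda(\lambda_0)|>\delta\}.$$
So, eventually, some $\sigma$ has $|\hat\mu_\sigma(\phi)-P(\phi)|\le2\delta$. Such conditions form a neighbourhood base at $P$. Since $\mathcal F$ is compact, Hausdorff convergence follows.

**Large deviations.** The free energies are eventually $1$-Lipschitz in $h$ for the separable seminorm $\sup_{P\in\mathcal K}|P(h)|$. So, almost surely, they converge for all $h$ simultaneously. The laws of $\hat\mu_\sigma$ are eventually supported in $\mathcal K$, and $\mathcal P$ is finite and Gateaux differentiable. These are the hypotheses of the abstract Gärtner–Ellis theorem [DZ, Cor. 4.6.14]. ∎

**Proof of Corollary 3.** Complete $W_*$ to an orthogonal matrix $(W_*,W_\perp)$. The elements of $\mathcal O_d$ are exactly the matrices
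$$W=W_*R+W_\perp\sigma(I-R^\top R)^{1/2},\qquad\|R\|\le1,\quad\sigma\in\mathcal O_{d-k_*}.$$
The vectors $g_i=W_\perp^\top x_i$ are independent of the marks, and the objective equals $\hat\mu_\sigma(h^R)$. The map $(R,P)\mapsto P(h^R)$ is jointly continuous. By Theorems 1 and 2, the maximum tends to $\max_R\max_{P\in\mathcal F}P(h^R)=\max_R\mathcal V(h^R)$. ∎

## 7. Proof of Theorem 4

Let $X$ have rows $X_i$. Almost surely $\|X\|\le C\sqrt n$ eventually. For unit vectors $u,v$, let $\hat P_{u,v}$ be the empirical law of $(X_i\cdot u,X_i\cdot v)$. By Theorem 2, the set of these laws converges to $\mathcal M_r$. Also,
$$m/n=\inf_{t,u,v}\Theta(t,\hat P_{u,v}),\qquad L/n=\sup_{t,u,v}\Theta(t,\hat P_{u,v}).$$
Weak convergence does not control ties at $A=0$, which matter as $t\to\infty$. Nor does it control outliers in $B^2$. We treat both below.

Call $(P,\Gamma)$ a *limit point* if, along a subsequence, $\hat P_{u_n,v_n}\to P$ weakly and the second-moment matrices converge to that of $P$ plus $\Gamma$. Then $P\in\mathcal M_r$ and $\Gamma\succeq0$.

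### 7.1 Ties and the threshold

**Lemma 7.1.** For each $\epsilon>0$ there is $c>0$ such that, almost surely for large $n$, every set $I$ of rows satisfies:

(a) if $|I|\le(r-\epsilon)n$, then $|X_I^\top\lambda|\ge c\sqrt n|\lambda|$ for all $\lambda$;

(b) if $|I|\ge(r+\epsilon)n$, then $|X_Iv|\ge c\sqrt n|v|$ for all $v$.

*Proof.* For a unit vector $\lambda$, the vector $X_I^\top\lambda$ has $d-1$ independent standard Gaussian coordinates. So $\mathbb P(|X_I^\top\lambda|\le2c\sqrt n)\le(Cc)^{d-1}$.

For a unit vector $v$, the variable $|X_i\cdot v|$ has the law of $|v_0+(1-v_0^2)^{1/2}g|$, with $g$ standard Gaussian. So $\mathbb P(|X_i\cdot v|\le s)\le Cs$, uniformly in $v$. This gives $\mathbb Ee^{-(X_i\cdot v)^2/c^2}\le Cc$, and hence $\mathbb P(|X_Iv|\le2c\sqrt n)\le e^{4n}(Cc)^{|I|}$.

Take a union bound over $I$ and over a $(c/C)$-net of the relevant sphere. In both cases the total is at most $C^nc^{\epsilon n/2}$, which is summable for small $c$. ∎

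**Lemma 7.2.** Almost surely the following holds. Suppose $\hat P_{u_n,v_n}\to P$ along a subsequence, and fix $\epsilon>0$ and $\varsigma=\pm1$. Then there are unit vectors $u_n'$ such that, along a further subsequence, the empirical law of $(X_i\cdot u_n,X_i\cdot u_n',X_i\cdot v_n)$ tends to the law of a triple $(A,A',B)$. With probability at least $1-3\epsilon$,
$$\operatorname{sgn}A'=\operatorname{sgn}A\ \text{ if }A\ne0,\qquad\operatorname{sgn}A'=\varsigma\ \text{ if }A=0 .$$

*Proof.* Let $\eta_n\to0$ so slowly that $I=\{i:|X_i\cdot u_n|\le\eta_n\}$ has $|I|/n\to P(A=0)$. By Lemma 7.1(b), $|I|<(r+\epsilon)n$ eventually.

Discard at most $2\epsilon n+1$ indices of $I$. By Lemma 7.1(a), there is $\theta_n$ with $|\theta_n|\le1/c$ and $X_i\cdot\theta_n=\varsigma$ on the remaining ones. Pass to a joint limit $(A,T,B)$, where $T$ corresponds to $X_i\cdot\theta_n$. Then $\mathbb P(A=0,\,T\ne\varsigma)\le2\epsilon$. Take $u_n'$ proportional to $u_n+\eta\theta_n$, with $\eta>0$ fixed and small. ∎

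Let $s^*=\min_u\#\{i:X_i\cdot u\le0\}$. The portmanteau theorem gives
$$e(r)\le\liminf\frac{s^*}n\le\limsup\frac{s^*}n\le\inf_{P\in\mathcal M_r}P(A\le0).$$
By Lemma 7.2 with $\varsigma=1$, the two ends agree. So $s^*/n\to e(r)$.

The count $s^*$ is nonincreasing in $d$, and it changes by at most one when a sample is added. Hence $e$ is nonincreasing and continuous. Clearly $e\le1/2$, and $e(0+)>0$ by [CRZ, Thm 2]. So $r_*$ exists and is unique.

If $r>r_*$, then eventually some $u$ has at most $d$ indices with $X_i\cdot u\le0$. Take $v$ orthogonal to these rows and let $t\to\infty$. This gives $m=0$, as in [CRZ, Thm 1].

If $r<r_*$, then for some $\epsilon>0$ every $u$ has at least $(r+\epsilon)n$ such indices. Lemma 7.1(b) gives $m\ge\psi(0)c^2n$.

If $e(r)>0$, then eventually every $u$ has an index with $X_i\cdot u<0$. The negative log-likelihood is then coercive, so the MLE exists. Since $e(r_*)=r_*>0$, continuity proves part 3.

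**The null case.** By decreasing approximation, $P(h)\le\mathcal V(h)$ holds for $P\in\mathcal F_{1,1/r}$ and bounded upper semicontinuous $h$. Take $h=-1\{z+b<0\}$, where $b$ is a linear function of the mark. Take $\Delta_0=1$ and $U=x^2/2$.

The law of $b$ is symmetric, so $\mathbb P(g+b<-s)\ge\Phi(-s)$ for $s\ge0$ and an independent standard Gaussian $g$. Therefore
$$P(z+b<0)\ge\mathbb E\min\Big(1,\frac{(g+b)_-^2}{x^2}\Big)-\frac r{x^2}\ge\Phi(-x)+\frac1{x^2}\Big(\int_0^xs^2\Phi'(s)\,ds-r\Big).$$
Directions with no $z$ component have error $1/2$. At $x=1.12$, we have $\Phi(-x)>0.131$ and the integral exceeds $0.1299$. So $e(0.13)>0.13$, that is, $r_*>0.13$.

### 7.2 Outliers

Let $W_2$ denote the quadratic Wasserstein distance.

**Lemma 7.3.** (a) For each $P\in\mathcal M_r$, almost surely $\min_{u,v}W_2(\hat P_{u,v},P)\to0$.

(b) Almost surely, every limit point $(P,\Gamma)$ has the following property. Let $\Omega$ be a finitely supported random vector with $\mathbb E\,\Omega\Omega^\top=\Gamma$, and put
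$$P_\epsilon=(1-\epsilon)P+\epsilon\operatorname{Law}(\Omega/\sqrt\epsilon).$$
Then $\inf_{P'\in\mathcal M_r}W_2(P',P_\epsilon)\to0$ as $\epsilon\to0$.

*Proof.* Condition on the marks. Write $o_\epsilon(1)$ for a term that vanishes as $n\to\infty$ and then $\epsilon\to0$. By the law of large numbers, any $\epsilon n$ marks have total squared norm $o_\epsilon(1)n$.

The function $\mathsf d_n(Q)=\min_{u,v}W_2(\hat P_{u,v},Q)$ is $\sqrt{2/n}$-Lipschitz in $G$. By Gaussian concentration, $\mathsf d_n-\mathbb E\mathsf d_n\to0$ almost surely, and
$$\mathbb P(\mathsf d_n(Q)\le\delta)\ge e^{-\delta^2n}\quad\Longrightarrow\quad\mathbb E\,\mathsf d_n(Q)\le3\delta.\tag{12}$$

Suppose that, with probability at least $n^{-2}$, some $\hat P_{u,v}$ is weakly within $o(1)$ of $P$. Delete the $o(n)$ rows of $(Xu,Xv)$ whose norm exceeds a sufficiently slowly growing cutoff. The remaining rows have empirical law $W_2$-close to $P$.

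Delete further rows, chosen uniformly, until the deleted set $I$ has size $\lfloor\epsilon n\rfloor$. For most choices the closeness persists. There are $e^{o_\epsilon(1)n}$ possible sets $I$. So for one *deterministic* $I$, the following event has probability at least $e^{-o_\epsilon(1)n}$:

$(*)$ For some $(u,v)$, the rows outside $I$ have empirical law within $o(1)$ of $P$ in $W_2$.

(a) By Theorem 2, the supposition holds for all large $n$. The event $(*)$ depends only on $G_{I^c}$, so we may choose $(u,v)$ as a function of $G_{I^c}$. With conditional probability at least $1/2$, the rows in $I$ then have total squared norm $o_\epsilon(1)n$. For every $\delta>0$, taking $\epsilon$ small verifies the hypothesis of (12) with $Q=P$. This proves (a).

(b) Apply Borel–Cantelli to a countable base of open sets of pairs (law, second-moment matrix). Almost surely, for every limit point, the supposition holds along a subsequence, with the second moments converging as well. Fix such a pair $(P,\Gamma)$. We may add to $(*)$ that the rows in $I$ have Gram matrix $n(\Gamma+o_\epsilon(1))$.

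The marks in $I$ are negligible. So the Gaussian part $Y$ of these rows also has Gram matrix $n(\Gamma+o_\epsilon(1))$. Let $Y^*$ be an $|I|\times2$ matrix whose rows have empirical law tending to $\operatorname{Law}(\Omega/\sqrt\epsilon)$. Its Gram matrix is $n(\Gamma+o(1))$. By polar decomposition, some orthogonal map of $\mathbb R^I$ takes $Y$ to within $o_\epsilon(1)\sqrt n$ of $Y^*$.

Replace $G_I$ by $OG_I$, with $O$ an independent Haar orthogonal matrix. This preserves the law of $G$. Covering the orbit of $Y$ by balls shows that, for $\epsilon$ small given $\delta$,
$$\mathbb P_O\big(\|OY-Y^*\|_F\le\delta\sqrt n/2\big)\ge(\delta/C)^{2\epsilon n}.$$
So for all small $\epsilon$, the hypothesis of (12) holds with $Q=P_\epsilon$ along the subsequence. A weak limit $P'$ of the minimizing laws lies in $\mathcal M_r$. By lower semicontinuity, $W_2(P',P_\epsilon)\le3\delta$. ∎

### 7.3 The limits of $m$ and $L$

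The map $\Theta(t,\cdot)$ is $W_2$-continuous. So Lemma 7.3(a) gives $\limsup m/n\le m_\infty$ and $\liminf L/n\ge L_\infty$.

For the reverse bounds, take near-optimizers $(t_n,u_n,v_n)$. Pass to a subsequence with $t_n\to t\in[0,\infty]$ and with limit point $(P,\Gamma)$.

**The minimum.** If $t<\infty$, Fatou's lemma bounds the limiting value below by $\Theta(t,P)\ge m_\infty$. If $t=\infty$, it gives the lower bound $\mathbb E[B^2;A<0]$. Lemma 7.2 with $\varsigma=1$ then gives
$$m_\infty\le\mathbb E[B^2;A'\le0]\le\mathbb E[B^2;A<0]+o_\epsilon(1).$$
Thus $m/n\to m_\infty$. By Section 7.1, this limit is positive when $r<r_*$.

**The maximum.** Since $\psi\le1$, the limiting value is at most $\Theta(t,P)+\Gamma_{22}$ if $t<\infty$. It is at most $\mathbb E[B^2;A\le0]+\Gamma_{22}$ if $t=\infty$.

Lemma 7.2 with $\varsigma=-1$ leaves $v_n$, and hence $\Gamma_{22}$, unchanged. It reduces the second case to the first. By continuity in $t$, it remains to show that
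$$\Theta(t,P)+\Gamma_{22}\le L_\infty\tag{13}$$
for every limit point and every $t\in(0,\infty)$.

This is clear if $\Gamma_{22}=0$. Otherwise we may assume $\Gamma_{11}>0$. Indeed, if $\Gamma_{11}=0$, replace $u_n$ by the normalization of $u_n+\eta v_n$, and let $\eta\to0$ at the end.

Let $\Omega$ be uniform on the two points
$$\Big(-\sqrt{\Gamma_{11}},\ -\Gamma_{12}/\sqrt{\Gamma_{11}}\pm\sqrt{\Gamma_{22}-\Gamma_{12}^2/\Gamma_{11}}\Big).$$
Then $\mathbb E\,\Omega\Omega^\top=\Gamma$. By Lemma 7.3(b), there are $P_\epsilon'\in\mathcal M_r$ with $W_2(P_\epsilon',P_\epsilon)\to0$. Couple $(A,B)\sim P'_\epsilon$ optimally with $P_\epsilon$.

The component of mass $1-\epsilon$ contributes $\Theta(t,P)+o(1)$ to $\Theta(t,P_\epsilon')$. On the component of mass $\epsilon$, the conditional law of $\sqrt\epsilon\,(A,B)$ tends to that of $\Omega$ in $W_2$. There $\psi(tA)\to1$ in probability, so this component contributes $\Gamma_{22}+o(1)$. Since $\Theta(t,P_\epsilon')\le L_\infty$, we obtain (13).

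Thus $L/n\to L_\infty$, which is finite because $L\le\|X\|^2$. ∎
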